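# Simple weight modules over affine and toroidal Lie superalgebras: the classification and Futorny's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the simple weight modules with finite-dimensional weight spaces over all affine Lie superalgebras, in terms of modules over finite-dimensional algebras. No assumption is made on the type, the level or the growth of the multiplicities. The classification extends to twisted toroidal Lie algebras and superalgebras in any number of variables. We also prove Futorny's 1997 conjecture that a simple weight module over an affine Lie algebra, with arbitrary weight multiplicities, is either dense or parabolically induced. We prove the same for affine Lie superalgebras.

## 1. Introduction

### 1.1. Previous results

We work over $\mathbb C$. A weight module is *Harish-Chandra* (HC) if its weight spaces are finite-dimensional.

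**Affine Lie algebras.** The simple integrable HC modules were classified by Chari and Pressley [C, CP], and the simple HC modules of nonzero level by Futorny and Tsylke [FT]. The general case is treated in the preprint of Dimitrov and Grantcharov [DG].

**Affine Lie superalgebras.** Several classes of simple HC modules have been described separately [EF, Y1, Y2, Y3, KRY, CFR]. The strongest result is due to Yousofzadeh [Y4]. It describes the remaining modules *with uniformly bounded multiplicities* as iterated twisted localizations of parabolically induced modules. It excludes $A(1,2l-1)^{(2)}$ and the untwisted algebras of type I; bounded modules over the latter are treated in [CFR]. Boundedness is a real restriction. It already fails for loop modules built from two infinite-dimensional generic highest weight modules.

**Toroidal Lie algebras.** The simple integrable HC modules are known [E, P1]. Pal [P2] studied modules whose eigenspaces for the degree derivations alone are finite-dimensional, a much stronger condition than HC. He classified them for untwisted algebras in at most two variables.

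**Futorny's conjecture.** A simple weight module is *dense* if its support is a whole coset of the root lattice. Futorny [F2] conjectured that every non-dense simple weight module over an affine Lie algebra is parabolically induced. For HC modules this is in [DG]. For arbitrary multiplicities it was known for $A_1^{(1)}$ [F1], for $A_2^{(2)}$ [B1], and for $A_2^{(1)},A_3^{(1)},A_4^{(1)}$ [B2].

### 1.2. Setting

Let $\Gamma=\mathbb Z^n$ with $n\ge1$. We fix:

- a free abelian group $P$ and a finite-dimensional graded Lie superalgebra $\mathfrak g=\bigoplus_{\alpha\in P}\mathfrak g^\alpha$ whose degrees generate $P$;
- commuting degree-preserving automorphisms $\sigma_1,\dots,\sigma_n$ with $\sigma_i^m=1$;
- an even subspace $\mathfrak h\subset\mathfrak g^0$, fixed pointwise by the $\sigma_i$, and a homomorphism $P\to\mathfrak h^*$ such that $[h,x]=\alpha(h)x$ for $x\in\mathfrak g^\alpha$;
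- an even supersymmetric invariant form $(\cdot|\cdot)$ of degree zero, preserved by the $\sigma_i$.

Our only hypothesis is the following.

**(H)** The spaces $\mathfrak g^\alpha$ with $\alpha(\mathfrak h)\ne0$ generate $\mathfrak g$. The form is either zero, or nonzero on $\mathfrak h$.

Let $\zeta$ be a primitive $m$-th root of unity and $\mathfrak g(k)=\{x:\sigma_ix=\zeta^{k_i}x\text{ for all }i\}$. Put
$$\mathfrak L=\bigoplus_{k\in\Gamma}\mathfrak g(k)t^k\oplus\mathcal K,\qquad [xt^k,yt^l]=[x,y]t^{k+l}+(x|y)K(k+l,k).$$
The central space $\mathcal K$ is spanned by symbols $K(k,a)$, where $k\in m\Gamma$ and $a\in\mathbb C^n$. They are linear in $a$ and satisfy $K(k,k)=0$. If the form is zero, we put $\mathcal K=0$. The algebra $\mathfrak L$ is graded by $Q=P\times\Gamma$.

In the *standard case*, $\mathfrak g$ is a simple Lie algebra or a basic classical simple Lie superalgebra, $\mathfrak h\neq0$ is a Cartan subalgebra of $\mathfrak g(0)_{\bar0}$, and $P\subset\mathfrak h^*$ is generated by the weights. Then (H) holds, because the nonzero weight spaces generate an ideal. Adjoining the degree derivations gives the affine algebras when $n=1$, and the twisted toroidal algebras when $n\ge2$.

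For the Kac–Moody form of $A(a-1,a-1)^{(1)}$, take $\mathfrak g=\mathfrak{sl}(a|a)$ and let $P$ be free on the simple roots. The derived Kac–Moody algebra is then a central quotient of $\mathfrak L$.

A simple weight module over the extended algebra is a simple $Q$-graded $\mathfrak L$-module. The grading determines the action of the degree derivations up to additive constants. From now on, modules are therefore graded by $Q$ (or by a specified quotient of $Q$) and by parity. "Homogeneous" refers to both gradings, and HC means that the graded pieces are finite-dimensional. Homomorphisms are even, and have degree zero unless stated otherwise. The *shifts* of $M$ are given by $M[\lambda]_\nu=M_{\nu+\lambda}$. We call $M$ *trivial* if $\mathfrak LM=0$.

### 1.3. Two constructions

Let $\xi:Q\to\mathbb Z$ be a homomorphism. Its sign gives a decomposition $\mathfrak L=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n^+$.

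**Induction.** For a simple $\mathfrak l$-module $N$, let $\operatorname{Ind}_\xi N$ be the unique simple quotient of $U(\mathfrak L)\otimes_{U(\mathfrak l+\mathfrak n^+)}N$. By PBW, the following conditions on a simple module $M$ are equivalent:

- $M\cong\operatorname{Ind}_\xi N$ for some $N$;
- $\xi$ is bounded above on $\operatorname{supp}M$;
- $\mathfrak n^+$ kills a nonzero vector of $M$.

We then say that $M$ is *$\xi$-induced*, and $N$ is its top $\xi$-component. We call $M$ *parabolically induced* if this holds for some $\xi\ne0$, and *cuspidal* otherwise.

**Loop modules.** Put
$$\Gamma_\xi=\Gamma\cap\ker\xi,\qquad \bar Q=Q/\Gamma_\xi,\qquad \Lambda=m\Gamma_\xi,\qquad A=\mathbb C[t^e:e\in\Lambda].$$
The quotient $\bar{\mathfrak L}=\mathfrak L/\operatorname{span}\{K(k,e):k\in m\Gamma,\ e\in\Lambda\}$ is a Lie superalgebra over $A$, with $t^eK(k,a)=K(k+e,a)$. Each of its $\xi$-components is a finitely generated $A$-module. Let $\bar{\mathfrak l}$ be the image of $\mathfrak l$. For a *cofinite* ideal $I\subset A$, meaning one of finite codimension, the algebra $\bar{\mathfrak l}/I\bar{\mathfrak l}$ is **finite-dimensional** and $\bar Q$-graded.

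The loop module of a $\bar Q$-graded $\mathfrak L$-module $V$ is the $Q$-graded module
$$\mathcal L(V)=\bigoplus_{\lambda\in Q}V_{\bar\lambda}\otimes \mathbf e^\lambda,\qquad x(v\otimes \mathbf e^\lambda)=xv\otimes \mathbf e^{\lambda+\deg x}.$$
For a character $\chi:Q\to\mathbb C^\times$, a superscript $\chi$ denotes the twist by the automorphism $x\mapsto\chi(\deg x)x$.

### 1.4. Results

**Theorem A (affine superalgebras).** *Let $n=1$, and let $\delta$ be the positive generator of $\Gamma$. Every nontrivial simple HC module is of exactly one of the following kinds.*

1. *$\operatorname{Ind}_\xi W$, where $\xi(\delta)>0$ and $W$ is a simple HC module over the finite-dimensional algebra $\mathfrak l$.*
2. *The same, with $\xi(\delta)<0$.*
3. *A simple direct summand of a level zero loop module $V\otimes\mathbb C[t^{\pm1}]$. Here $V$ is a simple $P$-graded HC module over the finite-dimensional algebra $\mathfrak g\otimes\mathbb C[t]/\prod_{i=1}^r(t-a_i)^N$, and the $a_i^m$ are nonzero and distinct.*

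*Conversely, all these modules are HC.*

This is the case $n=1$ of the next theorem.

**Theorem B (any number of variables).** *Consider pairs $(\xi,W)$, where $W$ is a nontrivial simple $\bar Q$-graded HC module over $\bar{\mathfrak l}/I\bar{\mathfrak l}$ for some cofinite ideal $I$.*

*(a) The module $\mathcal L(\operatorname{Ind}_\xi W)$ is HC. It is a finite direct sum of shifts of one simple module $M(\xi,W)$.*

*(b) Every nontrivial simple HC $\mathfrak L$-module is a shift of some $M(\xi,W)$, with either $\xi=0$ or $\xi|_\Gamma\ne0$.*

*(c) The module $M(\xi,W)$ determines $\xi|_\Gamma$ up to a positive factor. For fixed $\xi$, the modules $M(\xi,W)$ and $M(\xi,W')$ are isomorphic up to shift if and only if $W'$ is isomorphic, up to shift, to some $W^\chi$.*

**Corollary.** *Every cuspidal simple HC module is a summand of a loop module with $\xi=0$. The space $\mathcal K$ acts on it by zero, and its multiplicities are uniformly bounded.*

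In the last theorem, the affine Lie superalgebras are the symmetrizable ones in van de Leur's list [vdL], with linearly independent simple roots.

**Theorem C (Futorny's conjecture).** *A simple weight module over an affine Lie algebra or affine Lie superalgebra, with arbitrary weight multiplicities, is dense if and only if it is cuspidal.*

Theorem A removes the boundedness hypothesis and the type restrictions of [Y4], and replaces iterated localizations by loop modules. For affine Lie algebras it gives a proof independent of [FT, DG]. To our knowledge, Theorem B for $n\ge2$ and Theorem C are new already for Lie algebras, apart from the cases listed in §1.1.

As in the earlier work, modules over finite-dimensional algebras are the input of the classification; §6.4 discusses them. One module may arise from several $\xi$, just as a module may be highest weight for several Borel subalgebras.

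**Credits.** The dimension count in §3 adapts a device from the theory of Virasoro and Witt algebras [M1, LZ, MZ]. Section 5 adapts the $A$-cover of Billig and Futorny [BF]. Cones of injective roots are used as in [DMP]. The finiteness statement in Theorem B(a) is the phenomenon found by Berman and Billig [BB]. The main new tools are the identity (4.2) and the enlargement of holes in §7.

**Notation.** Let $\Delta\subset P$ consist of $0$, the degrees of $\mathfrak g$, and their negatives. We write $\mathfrak L_k$ for the part of $\Gamma$-degree $k$, and $x_e=t^ex$. A homogeneous element is *charged* if its $P$-degree $\alpha$ satisfies $\alpha(\mathfrak h)\ne0$. By (H), $\mathfrak g$ and $\mathfrak L$ are perfect. The charged elements generate $\mathfrak L$ modulo its centre, and hence generate $\mathfrak L$.

## 2. Criteria for parabolic induction

In this section $M$ is simple, with arbitrary multiplicities. Call a graded subspace $X\subset\mathfrak L$ *injective* if $Xv\ne0$ for every nonzero $v\in M$.

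**Lemma 2.1.** *Let $v\neq0$ be homogeneous, and let $\mathfrak n^+=X_1\oplus\dots\oplus X_s\oplus Y$ be a graded decomposition with $Yv=0$. Suppose that each $X_i$ is non-injective, has a single nonzero $P$-degree, and has a single $\xi$-degree. Then $M$ is $\xi$-induced.*

*Proof.* Let $U_p$ be the PBW filtration of $U(\mathfrak L)$. Choose a homogeneous $v_i\ne0$ killed by $X_i$. Then $v\in U_qv_i$ for some $q$. Since $U_{p+q}$ has only finitely many $P$-degrees, $(\operatorname{ad}X_i)^NU_{p+q}=0$ for large $N$. So for each $p$ we have $X_i^NU_pv=0$ for large $N$.

By PBW, $U(\mathfrak n^+)v=\sum X_1^{a_1}\cdots X_s^{a_s}v$. Working from the right, we see that the exponents of the nonzero terms are bounded. Hence $\xi$ is bounded on the degrees of $U(\mathfrak n^+)v$. A vector of maximal $\xi$-degree in this space is killed by $\mathfrak n^+$. ∎

**Lemma 2.2.** *If $M$ is cuspidal, the projection $\dot S$ of $\operatorname{supp}M$ to $P$ contains a coset of a finite-index subgroup.*

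*Proof.* Let $\Sigma$ be the set of $\alpha\ne0$ for which $\bigoplus_k\mathfrak L_{\alpha,k}$ is injective. Then $\dot S+\Sigma\subset\dot S$. By Lemma 2.1 with $Y=0$, no nonzero homomorphism $P\to\mathbb Z$ is nonpositive on $\Sigma$. So $\Sigma$ generates $P\otimes\mathbb Q$ as a cone, and the monoid it generates is a subgroup of finite index. ∎

**Lemma 2.3.** *Let $\phi:\Gamma\to\mathbb Z$ be a nonzero homomorphism. Suppose that each vector of $M$ is killed by $\mathfrak L_k$ for $\phi(k)\gg0$. Suppose also that, for some $\mu\in P$, the set $\{\phi(k):M_{\mu,k}\ne0\}$ is nonempty and bounded above. Then $M$ is $\xi$-induced for some $\xi$ whose restriction to $\Gamma$ is a positive multiple of $\phi$.*

*Proof.* Choose a homogeneous $0\ne v\in M_{\mu,k}$ with $\phi(k)$ maximal. Put $X_{\alpha,j}=\bigoplus_{\phi(l)=j}\mathfrak L_{\alpha,l}$. This space kills $v$ if $j\gg0$, and also if $\alpha=0$ and $j>0$.

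For each $\alpha\ne0$ such that some $X_{\alpha,j}$ is injective, let $j_\alpha$ be the largest such $j$. There are no integers $c_\alpha\ge0$ with $\sum c_\alpha\alpha=0$ and $\sum c_\alpha j_\alpha>0$. Otherwise, applying the corresponding injective spaces to $v$ would contradict the maximality of $\phi(k)$.

By Farkas' lemma there is a homomorphism $\eta:P\to\mathbb Q$ with $\eta(\alpha)+j_\alpha\le0$ for all these $\alpha$. Let $\xi$ be a positive multiple of $\eta+\phi$ with integer values. No $X_{\alpha,j}\subset\mathfrak n^+$ is injective. All but finitely many of them kill $v$, including all those with $\alpha=0$. Lemma 2.1 applies. ∎

## 3. A dichotomy for the multiplicities

Give $\mathbb R^n$ the sup norm. Put $B(c,r)=\{k\in\Gamma:|k-c|\le r\}$ and $\mathfrak L[c,r]=\bigoplus_{k\in B(c,r)}\mathfrak L_k$. For every $p\in\mathbb R^n$ and $l\in\Gamma$,
$$\mathfrak L_l=\sum_{k\in B(p,m)}[\mathfrak L_k,\mathfrak L_{l-k}].$$
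Modulo $\mathcal K$, this holds because $\mathfrak g$ is perfect and $B(p,m)$ meets every coset of $m\Gamma$. For the central part, note that $B(p,m)$ contains some $k\in m\Gamma$ together with all $k+m\epsilon_i$, where the $\epsilon_i$ are the standard basis vectors. Now use $[h_k,h_{l-k}]=K(l,k)$ for $h\in\mathfrak h$ with $(h|h)=1$.

It follows that for $r,r'\ge m$,
$$\mathfrak L[c+c',\,r+r'-2m]\subset\big[\mathfrak L[c,r],\mathfrak L[c',r']\big].\tag{3.1}$$
Indeed, write $l=p+p'$ with $|p-c|\le r-m$ and $|p'-c'|\le r'-m$.

For a vector $v$, let $\Omega(v)$ be the set of $c\in\mathbb R^n$ such that, for some $\varepsilon>0$, we have $\mathfrak L[\rho c,\rho\varepsilon]v=0$ for all large real $\rho$.

**Lemma 3.1.** *Let $M$ be simple and nontrivial, with arbitrary multiplicities. The set $\Omega(v)$ is the same for all homogeneous $v\ne0$; call it $\Omega(M)$. It is an open convex cone, possibly empty, and does not contain $0$. If $\mathfrak L[c,3m]$ kills a nonzero vector, then $c\in\Omega(M)$.*

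*Proof.* We have $\Omega(xv)\supset\Omega(v)$ and $\Omega(v+v')\supset\Omega(v)\cap\Omega(v')$. Simplicity gives the first claim. The set $\Omega(v)$ is open and stable under positive scaling, and it is stable under addition by (3.1). If it contained $0$, then $\mathfrak Lv=0$.

Suppose $\mathfrak L[c,3m]v=0$. Then (3.1) gives $\mathfrak L[jc,(j+2)m]v=0$ for all integers $j\ge1$. For large $\rho$ and $j=\lceil\rho\rceil$ we have $B(\rho c,\rho m/2)\subset B(jc,jm)$. Thus $c\in\Omega(v)$. ∎

**Proposition 3.2.** *A nontrivial simple HC module $M$ satisfies one of the following.*

*(i) For every $\mu\in P$, $\sup_k\dim M_{\mu,k}<\infty$.*

*(ii) There is a nonzero linear form $\phi$ on $\mathbb R^n$ with two properties. For every $\mu$, we have $M_{\mu,k}=0$ when $\phi(k)\gg0$. For every $\mu$ and $C$, $\dim M_{\mu,k}$ is bounded on the half-space $\phi(k)\ge C$.*

*Proof.* The graded dual $M^*$ is also nontrivial, simple and HC. Put $Z=\Omega(M)\cap-\Omega(M^*)$. This is an open convex cone not containing $0$. Let $D=\sup_c\dim\mathfrak L[c,3m]$, and for $p\in\mathbb R^n$ put
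$$d(\mu,p)=D\sum_{\alpha\in\Delta}\ \sum_{l\in B(p,3m)}\dim M_{\mu+\alpha,l}.$$
Then
$$\dim M_{\mu,k}>d(\mu,p)\ \Longrightarrow\ p-k\in Z.\tag{3.2}$$
Indeed, counting dimensions shows that $\mathfrak L[p-k,3m]$ kills a nonzero vector of $M_{\mu,k}$, and that $\mathfrak L[k-p,3m]$ kills a nonzero vector of $(M_{\mu,k})^*$. Lemma 3.1 gives (3.2).

Assume that (i) fails. Then $Z\ne\emptyset$, by (3.2) with $p=0$. Fix $c\in Z$. We claim that for every $\mu$,
$$d(\mu,\rho c)=0\quad\text{for }\rho\gg0.\tag{3.3}$$
Let $v$ be a homogeneous vector in one of the pieces counted by $d(\mu,\rho c)$. Then $\mathfrak L[-\rho c,3m]v$ lies in the fixed finite-dimensional space
$$X=\bigoplus_{\beta\in\Delta+\Delta}\ \bigoplus_{|l|\le6m}M_{\mu+\beta,l}.$$
Since $-c\in\Omega(M^*)$, the space $\mathfrak L[-\rho c,3m]$ kills $X^*\subset M^*$ for large $\rho$. Hence it kills $v$. If $v\ne0$, then $\Omega(M)$ contains both $c$ and $-c$, which is impossible. This proves (3.3).

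After a shift we may assume $M_{0,0}\ne0$. By (3.3), fix $p$ with $d(\alpha,p)=0$ for all $\alpha\in\Delta$. Let $u\notin Z$ and $\rho>0$. By (3.2), $d(0,\rho u)>0$. So $M_{\alpha,k}\ne0$ for some $\alpha\in\Delta$ and $k\in B(\rho u,3m)$. By (3.2) again, $p-k\in Z$. Dividing by $\rho$ and letting $\rho\to\infty$ gives $-u\in\overline Z$.

By convex separation, $Z\subset\{\phi>0\}$ for some nonzero linear form $\phi$. If $\phi(u)>0$, then $-u\notin\overline Z$, so $u\in Z$. Hence $Z=\{\phi>0\}$. Now (3.2) says that $\dim M_{\mu,k}\le d(\mu,p')$ whenever $\phi(k)\ge\phi(p')$. Together with (3.3), this is (ii). ∎

## 4. A linear recurrence

In this section $M$ is simple and HC. Let $\Lambda=m\Gamma_\xi$ for some $\xi$. We call $M$ *$\Lambda$-bounded* if $\sup_{e\in\Lambda}\dim M_{\lambda+e}<\infty$ for every $\lambda$. We write $M_{\lambda+\Lambda}=\bigoplus_{e\in\Lambda}M_{\lambda+e}$.

**Lemma 4.1.** *If $M$ is $\Lambda$-bounded, then $K(k,e)M=0$ for all $e\in\Lambda$. Thus $M$ is a module over $\bar{\mathfrak L}$.*

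*Proof.* Suppose $c=K(k,e)$ acts nontrivially. Then it acts bijectively. Take $h\in\mathfrak h$ with $(h|h)=1$. For $j=1,2$ put $b_j=h_{je}$ and $b_{-j}=c^{-1}h_{k-je}$. The operator $b_{\pm j}$ has degree $\pm je$, and $[b_j,b_{-j}]=j$. For $i+j\neq0$, the commutator $[b_i,b_j]$ is an $\mathfrak L$-endomorphism of $M$ of degree $(i+j)e$.

Fix $\lambda\in\operatorname{supp}M$. If one of these endomorphisms $T$ is nonzero, it is bijective. Then $[b_1,b_{-1}]=1$ on the nonzero finite-dimensional space $M_{\lambda+\mathbb Ze}/(T-1)M_{\lambda+\mathbb Ze}$. Taking traces gives a contradiction.

Otherwise the second Weyl algebra acts on $M_{\lambda+\mathbb Ze}$. By boundedness, its cyclic submodules have at most linear growth. This contradicts Bernstein's inequality: a nonzero module over the second Weyl algebra has Gelfand–Kirillov dimension at least $2$. ∎

### 4.1. The basic identity

Let $x,y$ be charged. Choose $h\in\mathfrak h$ with $[h,x]=ax$, $[h,y]=a'y$ and $aa'\ne0$. In this subsection $\Lambda$ may be any subgroup of $m\Gamma$ for which the operators $h_e$, $e\in\Lambda$, commute on $M$.

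Let $R$ be the polynomial ring in variables $u_e$, $e\in\Lambda$, over the group algebra of $\Lambda\times\Lambda$. Write the basis of this group algebra as $z^iw^j$, and put $s^e=z^ew^{-e}$. For a polynomial $g(u)$, let $g(h)$ be the operator obtained by substituting $u_e=h_e$. Define linear maps $\Phi,\Phi':R\to\operatorname{End}_{\mathbb C}M$ by
$$\Phi(gz^iw^j)=x_iy_j\,g(h),\qquad \Phi'(gz^iw^j)=(-1)^{|x||y|}y_jx_i\,g(h).$$
For $\gamma\in\Lambda$, the bracket $[x_{i+r\gamma},y_{j-r\gamma}]$ is an affine function of $r\in\mathbb Z$. Therefore $\Phi=\Phi'$ on the ideal $(s^\gamma-1)^2R$.

For a polynomial $\theta(u)$ and $\varepsilon,\varepsilon'\in\{0,1\}$, let $\theta^{\varepsilon\varepsilon'}\in R$ be obtained by substituting $u_e\mapsto u_e+\varepsilon az^e+\varepsilon'a'w^e$. The relations $[h_e,x_i]=ax_{i+e}$ and $[h_e,y_j]=a'y_{j+e}$ give, for $F=gz^iw^j$,
$$\begin{aligned}\Phi(\theta^{00}F)&=x_iy_j\,\theta(h)g(h),&\Phi(\theta^{01}F)&=x_i\,\theta(h)\,y_j\,g(h),\\ \Phi(\theta^{11}F)&=\theta(h)\,x_iy_j\,g(h),&\Phi'(\theta^{10}F)&=\pm\, y_j\,\theta(h)\,x_i\,g(h).\end{aligned}\tag{4.1}$$
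Finally, put $q_e=u_eu_{-e}$. Direct expansion gives
$$q_e^{11}-q_e^{10}-q_e^{01}+q_e^{00}=aa'\,(s^e+s^{-e}).\tag{4.2}$$

### 4.2. Two consequences

An element of a $\mathbb C$-algebra is *algebraic* if it is a root of a nonzero polynomial over $\mathbb C$.

**Proposition 4.2.** *Let $M$ be $\Lambda$-bounded, let $x,y\in\bar{\mathfrak L}$ be homogeneous, and let $\lambda\in Q$. There is a cofinite ideal $I\subset A$ such that*
$$\sum_ef_e\,x_{i+e}\,y_{j-e}=0\quad\text{on }M_{\lambda+\Lambda}$$
*for all $i,j\in\Lambda$ and all $\sum f_et^e\in I$.*

*Proof.* The elements of $A$ with this property form an ideal. So it suffices, for each $0\ne\gamma\in\Lambda$, to find a nonzero polynomial in $t^\gamma$ with this property. By Lemma 4.1, §4.1 applies.

*Step 1.* Let $r=\operatorname{rk}\Lambda$. Let $e_1,\dots,e_r\in\Lambda$ be linearly independent, and let $\theta=\prod q_{e_i}^{c_i}$ with all $c_i\ge1$. We claim that $\theta(h)$ is algebraic on each $M_{\nu+\Lambda}$.

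The operator $\theta(h)$ has degree zero. On a generalized eigenspace with nonzero eigenvalue, all the $h_{\pm e_i}$ are bijective. Hence the set of nonzero eigenvalues on $M_{\nu+e}$ depends only on the class of $e$ in the finite group $\Lambda/\sum\mathbb Ze_i$. So there are finitely many eigenvalues on $M_{\nu+\Lambda}$. The Jordan blocks have bounded size, which proves the claim.

*Step 2.* Suppose $x,y$ are charged. Consider the ideal
$$J=\{F\in R:\ \Phi\big((s^\gamma-1)^2FR\big)\,M_{\lambda+\Lambda}=0\}.$$
For $\theta$ as in Step 1, apply (4.1) to suitable polynomials in $\theta$. This shows that all four elements $\theta^{\varepsilon\varepsilon'}$ are algebraic in $R/J$. It suffices to show that $s^\gamma$ is algebraic in $R/J$.

Suppose it is not. Then there is a prime ideal $\mathfrak p\supset J$ disjoint from the multiplicative set $\mathbb C[s^\gamma]\setminus\{0\}$. We work in the domain $R/\mathfrak p$. There, algebraic elements are scalars, and $s^\gamma$ is transcendental.

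For fixed $\varepsilon,\varepsilon'$, the set $\{e:q_e^{\varepsilon\varepsilon'}\notin\mathbb C\}$ does not span $\Lambda\otimes\mathbb Q$. Indeed, suppose it contains independent $e_1,\dots,e_r$, and put $p_i=q_{e_i}^{\varepsilon\varepsilon'}$. Both $p_1p_2\cdots p_r$ and $p_1^2p_2\cdots p_r$ are nonzero scalars. Hence $p_1$ is a scalar, a contradiction.

The subgroup $\{e:s^e\in\mathbb C\}$ does not span either, since it contains no nonzero multiple of $\gamma$. A lattice is not covered by finitely many proper subspaces, so we can choose $e$ outside these five sets. By (4.2), $s^e+s^{-e}\in\mathbb C$. Then $s^e$ is algebraic, and so $s^e\in\mathbb C$. This contradicts the choice of $e$.

*Step 3.* Let $x^1,\dots,x^p$ be charged. Consider the linear map
$$z_1^{i_1}\cdots z_p^{i_p}\longmapsto x^1_{i_1}\cdots x^p_{i_p}\big|_{M_{\lambda+\Lambda}}$$
on the group algebra of $\Lambda^p$. Let $J'$ be the largest ideal in its kernel. By Step 2, applied on the appropriate coset, each $(z_b/z_{b+1})^\gamma$ is algebraic modulo $J'$. Products of commuting algebraic elements are algebraic. So $(z_b/z_c)^\gamma$ is algebraic modulo $J'$ for all $b<c$.

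An arbitrary homogeneous $x$ is a linear combination of iterated brackets of charged elements. We obtain $x_i$ by multiplying one chosen entry of each bracket by $t^i$. The same holds for $y$. Thus $x_iy_j$ is a linear combination, with coefficients independent of $i,j$, of finitely many products $x^1\cdots x^b_i\cdots x^c_j\cdots x^p$. The product of the corresponding polynomials in $t^\gamma$ has the required property. ∎

**Proposition 4.3.** *In case (ii) of Proposition 3.2, the group $\phi(\Gamma)$ is discrete.*

*Proof.* The algebra $\mathfrak L$ is perfect and generated by charged elements, and $M$ is nontrivial. So there are charged $x,y$ and a homogeneous $v\in M_\lambda$ with $xyv\ne0$. Choose $h,a,a'$ as in §4.1. Choose $C\ge0$ such that $M_{\lambda+\deg y+k}=0$ whenever $\phi(k)>C$. Let $N$ bound the multiplicities on the set
$$\mathcal W=\{\lambda+\varepsilon\deg x+\varepsilon'\deg y+k:\ \varepsilon,\varepsilon'\in\{0,1\},\ k\in\Gamma,\ \phi(k)\ge-C-1\}.$$
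Suppose $\phi(\Gamma)$ is not discrete. Then we can take $e\in m\Gamma$ with $\phi(e)>0$ as small as we like in terms of $N,a,a'$.

First, the scalar by which $K(0,e)$ acts is zero. Otherwise take the largest $i\ge0$ with $M_{\lambda+ie}\ne0$. A nonzero vector of this degree generates a Fock module over a Heisenberg algebra in the direction $e$. Thus $\dim M_{\lambda+(i-N-1)e}$ is at least the number of partitions of $N+1$, which exceeds $N$. For small $\phi(e)$ this degree lies in $\mathcal W$, a contradiction.

So the $h_{je}$ commute on $M$, and §4.1 applies to the subgroup $\mathbb Ze$. Since $h_e$ is locally nilpotent, $(h_eh_{-e})^N$ vanishes on every piece with degree in $\mathcal W$.

Let $j\ge0$ be maximal with $x_{-je}y_{je}v\ne0$. Then $j\phi(e)\le C$. Form $\Phi$ using $x'=x_{-je}$ and $y'=y_{je}$. Write $s=s^e$ and put
$$F=(1-s^{-1})^2(1+s^{-2})^{4N}.$$
By the maximality of $j$, $\Phi(s^{-r})v=0$ for $r>0$. Hence $\Phi(F)v=x'y'v\ne0$.

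On the other hand, raising (4.2) to the power $4N$ gives
$$F=(s-1)^2\sum_{\varepsilon,\varepsilon'}(q_e^{\varepsilon\varepsilon'})^N\,G_{\varepsilon\varepsilon'}.$$
Here the $G_{\varepsilon\varepsilon'}$ are polynomials in $u_{\pm e},z^{\pm e},w^{\pm e}$ that depend only on $N,a,a'$. By (4.1), $\Phi(F)v$ is a sum of terms in each of which $(h_eh_{-e})^N$ is applied to a vector of degree
$$\lambda+\varepsilon\deg x'+\varepsilon'\deg y'+re,$$
with $|r|$ bounded independently of $e$. For small $\phi(e)$ all these degrees lie in $\mathcal W$. So $\Phi(F)v=0$, a contradiction. ∎

## 5. Periodicity

We use the following observation repeatedly.

**(R)** Let $I\subset A$ be cofinite, and let $E\subset\Lambda$ be a finite set such that the $t^e$, $e\in E$, span $A/I$. Every translate $i+E$ has the same property, since $t^i$ is a unit. So if a nonzero linear map $f$ on $A$ kills $I$, then the set $\{e:f(t^e)\ne0\}$ meets every translate of $E$.

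**Proposition 5.1.** *Let $M=\operatorname{Ind}_\xi N$ be a nontrivial simple HC module which is $\Lambda$-bounded, where $\Lambda=m\Gamma_\xi$. Then some finite-index subgroup $\Lambda'\subset\Lambda$ acts on $M$ by $\mathfrak L$-automorphisms $T_e$, with $T_e$ of degree $e$.*

*Proof.* The functor $\operatorname{Ind}_\xi$ respects isomorphisms and shifts, so it suffices to construct the action on $N$. Since $M$ is nontrivial, $\bar{\mathfrak l}N=N$.

*Step 1: the cover.* For $x\in\bar{\mathfrak l}$ and $v\in N$, define a function $\psi(x,v):\Lambda\to N$ by $i\mapsto x_iv$. Let $\hat N$ be the span of these functions, graded by $\deg\psi(x,v)=\deg x+\deg v$. It is a module under the pointwise action of $\bar{\mathfrak l}$, because
$$y\,\psi(x,v)=\psi([y,x],v)+(-1)^{|x||y|}\psi(x,yv).$$
Translation of the argument by $e$ is an automorphism $\tau_e$ of $\hat N$ of degree $e$. Evaluation at $i\in\Lambda$ is a surjection $\hat N\to N[i]$.

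*Step 2: $\hat N$ is HC.* Let $X$ be a finite homogeneous generating set of the $A$-module $\bar{\mathfrak l}$. Since $N=\bar{\mathfrak l}N$, the space $\hat N_\lambda$ is spanned by elements $\psi(x_e,y_{j-e}v)$, where $x,y\in X$, $e,j\in\Lambda$, and $v\in N_{\lambda-\deg x-\deg y-j}$.

Only finitely many pairs $(x,y)$ and cosets of $\Lambda$ occur here. So Proposition 4.2 gives one cofinite ideal $I$ that is killed by all the maps $t^e\mapsto\psi(x_e,y_{j-e}v)$. With $E$ as in (R),
$$\hat N_\lambda=\sum_{x\in X}\sum_{e\in E}\psi(x_e,N_{\lambda-\deg x-e}),$$
which is finite-dimensional.

*Step 3: the subgroup $\Lambda_N=\{i\in\Lambda:N[i]\cong N\}$ has finite index.* Choose homogeneous $x,y\in\bar{\mathfrak l}$ and $v\in N$ with $xyv\ne0$. Put $\lambda=\deg(yv)$ and $S=\{i\in\Lambda:N_{\lambda+i}\ne0\}$. Apply Proposition 4.2 and (R) to the map $t^e\mapsto x_ey_{-e}v$. This shows that finitely many translates of $S$ cover $\Lambda$.

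The module $\hat N$ surjects onto any finite direct sum of pairwise non-isomorphic modules $N[i]$. Hence the $N[i]$ with $i\in S$ fall into at most $\dim\hat N_\lambda$ isomorphism classes. So finitely many cosets of $\Lambda_N$ cover $S$, and therefore finitely many cover $\Lambda$.

*Step 4: commutativity.* For $i$ in a basis of $\Lambda_N$, choose an automorphism $T_i$ of $N$ of degree $i$. By Schur's lemma, $T_iT_j=c_{ij}T_jT_i$ with $c_{ij}\in\mathbb C^\times$.

The space $\operatorname{Hom}_{\bar{\mathfrak l}}(\hat N,N)$ is nonzero. Its nonzero elements are surjective, so it embeds in $\operatorname{Hom}_{\mathbb C}(\hat N_\lambda,N_\lambda)$. Let $d<\infty$ be its dimension. The invertible operators $\varphi\mapsto T_i\varphi\tau_{-i}$ on this space satisfy the same commutation relations as the $T_i$. Taking determinants gives $c_{ij}^d=1$. Hence the $T_i^d$ commute, and we take $\Lambda'=d\Lambda_N$. ∎

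## 6. Proof of the classification

### 6.1. Theorem B(a)

Put $V=\operatorname{Ind}_\xi W$, a $\bar Q$-graded module. It can be formed over $\bar{\mathfrak L}/I\bar{\mathfrak L}$, whose $\xi$-components are finite-dimensional. So $I\bar{\mathfrak L}V=0$, and PBW shows that $V$ is HC. Hence $\mathcal L(V)$ is HC.

Let $\pi:\mathcal L(V)\to V$ send $v\otimes\mathbf e^\lambda$ to $v$. Fix a homogeneous $x\in\bar{\mathfrak L}$ and $\mu\in\bar Q$ with $xV_\mu\ne0$. A nonzero submodule $X\subset\mathcal L(V)$ satisfies $\pi(X)=V$. So it contains some $v\otimes\mathbf e^\lambda$ with $\bar\lambda=\mu$ and $xv\ne0$.

By (R), $X_{\lambda+\deg x+e}\ne0$ for some $e$ in each translate of $E$. The preimage of $\mu$ in $Q$ is a finite union of cosets of $\Lambda$. Hence there is a finite set $F\subset Q$ such that $X_F=\bigoplus_{\nu\in F}X_\nu$ is nonzero for *every* nonzero submodule $X$.

Choose $X\neq0$ with $\dim X_F$ minimal. The submodule $M$ generated by $X_F$ is then simple. Since $\pi(M)=V$, we have $\mathcal L(V)=\sum_{k\in\Gamma_\xi}\mathbf e^kM$. So $\mathcal L(V)$ is a direct sum of shifts of $M$. The sum is finite, because each summand meets the finite-dimensional space $\mathcal L(V)_F$. ∎

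### 6.2. Theorem B(b)

Let $M$ be nontrivial, simple and HC. In case (i) of Proposition 3.2, take $\xi=0$. In case (ii), Proposition 4.3 lets us assume $\phi(\Gamma)=\mathbb Z$, and we take $\xi$ from Lemma 2.3. In both cases $M$ is $\xi$-induced and $\Lambda$-bounded. So Lemma 4.1 and Proposition 5.1 apply.

Each space $M_{\lambda+\Gamma_\xi}$ is free of finite rank over the group algebra of $\Lambda'$. Hence $M/\sum_{e\in\Lambda'}(T_e-1)M$ is a nonzero cyclic $\bar Q$-graded HC module over $\bar{\mathfrak L}$. Let $V$ be a simple quotient of it. The map $v\mapsto\bar v\otimes\mathbf e^{\deg v}$ is a nonzero homomorphism $M\to\mathcal L(V)$, so it is an embedding.

Since $\xi$ is bounded above on $\operatorname{supp}V$, we have $V=\operatorname{Ind}_\xi W$ for a nontrivial simple HC $\bar{\mathfrak l}$-module $W$. It remains to find a cofinite $I$ with $I\bar{\mathfrak l}W=0$.

For charged $x$ and $\mu\in\bar Q$, the subspace $\{f\in A:(fx)V_\mu=0\}$ has finite codimension. It is an ideal, because $h_e$ preserves $V_\mu$ and $[h_e,fx]=\alpha(h)t^efx$, where $\alpha$ is the $P$-degree of $x$. Now expand iterated brackets as in Step 3 of Proposition 4.2. This gives, for every homogeneous $x$ and every $\mu$, a cofinite ideal $I$ with $(Ix)V_\mu=0$.

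Since $\bar{\mathfrak l}$ is finitely generated over $A$, there is a cofinite $I$ such that $I\bar{\mathfrak l}$ kills a nonzero piece of $W$. The vectors killed by the ideal $I\bar{\mathfrak l}$ form a submodule. Hence $I\bar{\mathfrak l}W=0$. ∎

### 6.3. Theorem B(c) and Theorem A

We claim that $\Omega(M(\xi,W))=\{c\in\mathbb R^n:\xi(c)>0\}$. If $\xi|_\Gamma\ne0$, the inclusion $\supset$ is clear, and Lemma 3.1 forces equality. If $\xi|_\Gamma=0$, choose $x$ and $v$ with $xv\ne0$. By (R), $x_ev\neq0$ for some $e$ in every translate of $E$, so $\Omega$ is empty. This proves the first statement of (c).

Put $V=\operatorname{Ind}_\xi W$ and $V'=\operatorname{Ind}_\xi W'$. Rescaling $\mathbf e^\lambda$ by $\chi(\lambda)$ gives $\mathcal L(V)\cong\mathcal L(V^\chi)$. This proves the "if" part.

Conversely, after a shift, suppose that $\mathcal L(V)$ and $\mathcal L(V')$ have a common simple summand. Then the space of $\bar Q$-graded homomorphisms $\mathcal L(V)\to V'$ is nonzero. It is finite-dimensional, because $\mathcal L(V)$ is finitely generated. The group $\Gamma_\xi$ acts on it through multiplication by the $\mathbf e^k$. Take a common eigenvector, and extend its character to a character $\chi$ of $Q$. The eigenvector has the form $v\otimes\mathbf e^\lambda\mapsto\chi(\lambda)\varphi(v)$, where $\varphi:V^\chi\to V'$ is an isomorphism. Taking top components gives $W^\chi\cong W'$. This proves (c).

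Now let $n=1$. If $\xi(\delta)\ne0$, then $\Gamma_\xi=0$ and $M(\xi,W)=\operatorname{Ind}_\xi W$.

If $\xi=0$, then $A=\mathbb C[t^{\pm m}]$ and $\bar{\mathfrak L}=\bigoplus_{j=0}^{m-1}\mathfrak g(j)t^jA$. Shrinking $I$, we may assume that it is generated by $\prod_i(t^m-a_i^m)^N$, with the $a_i^m$ nonzero and distinct. The natural map from $A/I$ to $\mathcal B=\mathbb C[t]/\prod_i(t-a_i)^N$ is an isomorphism, and $t$ is a unit in $\mathcal B$. Hence $\bar{\mathfrak L}/I\bar{\mathfrak L}\cong\mathfrak g\otimes\mathcal B$. Theorem A follows, and its three cases are disjoint by (c). ∎

### 6.4. The finite-dimensional input, and the Corollary

Let $V$ be a simple HC module over a finite-dimensional Lie superalgebra graded by a lattice. Fix a homogeneous basis of the algebra. An even basis vector of nonzero degree is ad-nilpotent, so it acts on $V$ injectively or locally nilpotently. Let $C(V)$ be the monoid generated by the degrees of the injective ones.

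Put these injective vectors first in a PBW ordering. Every other basis vector is odd or acts locally finitely. Hence there is a finite set $F$ with
$$\operatorname{supp}V\subset F+C(V).\tag{6.1}$$
Also $\dim V_{\mu+c}\ge\dim V_\mu$ for all $c\in C(V)$.

*Proof of the Corollary.* The trivial module is not cuspidal. By Theorem B(b), a cuspidal HC module is therefore a shift of some $M(0,V)$. By (6.1), no nonzero homomorphism $P\to\mathbb Z$ is nonpositive on $C(V)$. So $C(V)$ is a finite-index subgroup of $P$, and $\dim V_\mu$ is constant on its cosets. ∎

We finish by identifying the input of Theorem A in the standard case.

For kinds 1 and 2, the input is the theory of weight modules over finite-dimensional Levi subalgebras [M2, DMP]. The earlier classifications use the same input.

For kind 3, let $\mathfrak t\supset\mathfrak h$ be a Cartan subalgebra of $\mathfrak g_{\bar0}$. The simple $\mathfrak g\otimes\mathcal B$-modules with finite-dimensional $\mathfrak t$-weight spaces are classified in [L, CFR], in terms of parabolic induction and evaluation modules. If $\mathfrak h=\mathfrak t$, these are exactly the modules $V$ we need. In the twisted case we have the following criterion, with $C(V)$ formed from the $\mathfrak t$-roots.

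**Proposition 6.1.** *The modules $V$ in Theorem A(3) are exactly the nontrivial simple $\mathfrak g\otimes\mathcal B$-modules with finite-dimensional $\mathfrak t$-weight spaces for which no nonzero element of $C(V)$ vanishes on $\mathfrak h$.*

*Proof.* If $V$ has finite-dimensional $\mathfrak h$-weight spaces, then $\mathfrak t$ has an eigenvector. By simplicity, $V$ is then a $\mathfrak t$-weight module. A nonzero element of $C(V)$ vanishing on $\mathfrak h$ would produce an infinite-dimensional $\mathfrak h$-weight space.

Conversely, suppose some $\mathfrak h$-weight space is infinite-dimensional. By (6.1), infinitely many elements of $C(V)$ have the same restriction to $\mathfrak h$. By Dickson's lemma, two of them differ by a nonzero element of $C(V)$. This element vanishes on $\mathfrak h$. ∎

## 7. Proof of Futorny's conjecture

This section uses only §2 and Lemma 3.1, where the multiplicities are arbitrary. Here $n=1$. In the standard realization $\delta$ is a root, so $Q$ is the root lattice.

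The support of a parabolically induced module lies in a half-space, so such a module is not dense. Suppose now that $M$ is cuspidal and not dense. We derive a contradiction.

Let $H=Q\setminus\operatorname{supp}M$ be the set of *holes*, and shift so that $0\in H$. An element $h$ of the Cartan subalgebra acts on $M_\lambda$ by a scalar $\langle\lambda,h\rangle$, which is an affine function of $\lambda\in Q$. Call a subgroup $Q'\subset Q$ *thick* if $H\cap Q'$ contains a translate of every finite subset of $Q'$. Let $Q_0$ be the subgroup generated by the even real roots.

**Step 1: $Q_0$ is thick.** Choose even real roots $\gamma_1,\dots,\gamma_r$ generating $Q_0$. A *$j$-box of size $N$* is a set
$$\lambda+\{c_1\gamma_1+\dots+c_j\gamma_j:\ c_i\in\mathbb Z,\ 0\le c_i\le N\},\qquad\lambda\in Q_0.$$
We show by induction on $j$ that $H$ contains $j$-boxes of every size. For $j=0$ this holds because $0\in H$.

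Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple for $\gamma=\gamma_j$. Take a $(j-1)$-box of size $2N$ in $H$. It contains a $(j-1)$-box $B$ of size $N$ on which $\operatorname{Re}\langle\cdot,h\rangle$ is everywhere $\ge0$ or everywhere $\le0$. To find $B$, start at the centre and move in each coordinate in the direction that preserves the sign at the centre.

Each of $e$ and $f$ acts injectively or locally nilpotently.

- If $e$ is injective, then $B-\mathbb Z_{\ge0}\gamma\subset H$.
- If $f$ is injective, then $B+\mathbb Z_{\ge0}\gamma\subset H$.
- Otherwise $M$ is a sum of finite-dimensional $\mathfrak{sl}_2$-modules. Then $f:M_{\lambda+\gamma}\to M_\lambda$ is injective when $\langle\lambda,h\rangle\ge0$, and $e:M_{\lambda-\gamma}\to M_\lambda$ is injective when $\langle\lambda,h\rangle\le0$. So one of the sets $B\pm\mathbb Z_{\ge0}\gamma$ lies in $H$.

In each case $H$ contains a $j$-box of size $N$.

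**Step 2: $Q$ is not thick.** Suppose it is. By Lemma 2.2, there are $\mu\in\dot S$ and $p\in\mathbb Z$ with $(\mu+\Delta)\times B(p,3m)\subset H$. For every $k$, the space $\mathfrak L[p-k,3m]$ then kills $M_{\mu,k}$.

By Lemma 3.1, $p-k\in\Omega(M)$ whenever $M_{\mu,k}\ne0$. So $\Omega(M)$ is one of the two open half-lines, and all these $k$ lie on the corresponding side of $p$. Lemma 2.3, with $\phi=\pm\mathrm{id}$, shows that $M$ is parabolically induced. This is a contradiction.

For affine Lie algebras $Q_0=Q$, so Steps 1 and 2 already prove Futorny's conjecture.

**Step 3: superalgebras other than the untwisted ones of type I.** For these algebras $2Q\subset Q_0$. For untwisted type II, this holds because $\delta\in Q_0$ and the even root lattice of $\mathfrak g$ has index $2$ in $P$. The twisted types are
$$A(2k,2l-1)^{(2)},\quad A(2k-1,2l-1)^{(2)}\ \text{with }(k,l)\neq(1,1),\quad A(2k,2l)^{(4)},\quad D(k+1,l)^{(2)}.$$
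For them, the root tables [vdL, Y1] show that $Q$ lies in the integer span of $\delta,\epsilon_i,\delta_j$, and that $2\delta,2\epsilon_i,2\delta_j\in Q_0$.

Let $Q'\supset Q_0$ be thick. Let $\beta$ be a simple root, with Chevalley generators $e,f$ and $h=[e,f]$. We show that $Q'+\mathbb Z\beta=Q'\cup(Q'+\beta)$ is thick.

The Cartan matrix has no zero row, so there is $\gamma\in2Q$ with $\gamma(h)\ne0$. Given a finite set $B\subset Q'$, choose $\lambda\in Q'$ such that
$$\lambda+j\gamma+\big(B\cup(B+2\beta)\big)\subset H\qquad(0\le j\le|B|).$$
For at least one of these $j$, the function $\langle\cdot,h\rangle$ has no zero on $\lambda+j\gamma+B+\beta$. A vector with degree in that set is killed by $e$ and $f$, hence by $h$, so it is zero. Thus $H$ contains the translate of $B\cup(B+\beta)$ by $\lambda+j\gamma$, as required.

Adjoining the simple roots one at a time shows that $Q$ is thick. This contradicts Step 2.

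**Step 4: untwisted type I.** Here $\mathfrak g$ is $\mathfrak{sl}(a|b)$ with $a+b\ge3$, or $\mathfrak{osp}(2|2b)$. There is a homomorphism $\ell:P\to\mathbb Z$ giving a grading $\mathfrak g=\mathfrak u^-\oplus\mathfrak g_{\bar0}\oplus\mathfrak u^+$ in degrees $-1,0,1$. The algebra $\mathfrak s=[\mathfrak g_{\bar0},\mathfrak g_{\bar0}]$ is nonzero and semisimple, with root lattice $P_0=\ker\ell$. Moreover,
$$[\mathfrak s,\mathfrak u^\pm]=\mathfrak u^\pm,\qquad[\mathfrak u^+,\mathfrak u^-]=\mathfrak g_{\bar0},\qquad Q_0=P_0\times\mathbb Z.$$

Each of the subalgebras $X^\pm=\mathfrak u^\pm\otimes\mathbb C[t^{\pm1}]$ has zero bracket. Both are injective, since $M$ is not $(\pm\ell)$-induced. By Lemma 2.2, every point of $P_0$ is within bounded distance of $\dot S$. Applying $X^\pm$ a bounded number of times shows that it is also within bounded distance of $\dot S\cap P_0$.

By Step 1, we can therefore choose $\mu\in\dot S\cap P_0$ and $p\in\mathbb Z$ such that
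$$M_{\nu,l}=0\quad\text{for }\ \nu\in P_0\cap(\mu+\Delta+\Delta+\Delta+\Delta),\ \ |l-p|\le1.\tag{7.1}$$
We may also assume that $\mathfrak h\cap\mathfrak s$ has nonzero weight in $P$-degree $\mu$, since this excludes at most one $\mu\in P_0$.

We use the following consequence of (7.1).

$(*)$ Let $0\neq u\in M_{\nu,k}$ with $\nu\in P_0\cap(\mu+\Delta+\Delta)$. Then $\mathfrak st^lu=0$ whenever $|l|$ is large and $l$ has the sign of $p-k$.

Indeed, $|p-k|\ge2$, and $\mathfrak st^c$ kills $u$ for the three integers $c$ with $|c-(p-k)|\le1$. Since $\mathfrak s$ is perfect, iterated brackets give $(*)$.

Take a nonzero homogeneous vector $v_0$ of $P$-degree $\mu$. By injectivity, choose homogeneous $y\in X^-$ and $x,x'\in X^+$ such that
$$v_1=yv_0,\qquad v_2=xv_1,\qquad v_3=x'v_2$$
are nonzero. Apply $(*)$ to $v_2$. The two signs are symmetric, so assume that $\mathfrak st^lv_2=0$ for $l\gg0$.

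By (7.1), $\mathfrak u^+t^c$ kills $v_1$ for some $c$. It also kills $v_2$, because $X^+$ has zero bracket. Bracketing with $\mathfrak st^l$ shows that $(\mathfrak s+\mathfrak u^+)t^l$ kills $v_2$ for $l\gg0$. The same then holds for $v_3=x'v_2$.

By (7.1) again, $\mathfrak u^-t^{c'}$ kills $v_3$ for some $c'$. Bracketing with $\mathfrak st^l$ gives $\mathfrak u^-t^lv_3=0$ for $l\gg0$. Hence $\mathfrak L_lv_3=0$ for $l\gg0$. By Lemma 3.1, every vector of $M$ is killed by $\mathfrak L_l$ for $l\gg0$.

Finally, let $u\in M_{\mu,k}$ with $k>p$. By $(*)$ and the preceding paragraph, $\mathfrak st^{l}$ and $\mathfrak st^{-l}$ both kill $u$ for $l\gg0$. For $z,z'\in\mathfrak s$, the element $[z,z']+l(z|z')K(0,1)$ therefore kills $u$ for all large $l$. So $\mathfrak su=0$, and $u=0$ by the choice of $\mu$.

Both hypotheses of Lemma 2.3 now hold, so $M$ is parabolically induced. This contradiction proves Theorem C. ∎
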